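\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{thmA*}{Theorem A}
\newtheorem*{thmB*}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Ht}{\mathbf H}
\newcommand{\Hb}{\overline{\mathbf H}}
\newcommand{\V}{\mathsf V}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\G}{\Gamma}
\newcommand{\J}{\mathsf J}
\newcommand{\HS}{\mathsf H}
\newcommand{\CP}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\EE}{\mathcal E}
\newcommand{\hx}{\hat\xi}
\newcommand{\he}{\hat\eta}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Isom}{Isom}

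\begin{document}

\title[Crooked fundamental domains]
{Crooked fundamental domains for complete affine $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57M50, 20H10, 53C50}
\keywords{Margulis spacetime, crooked plane, proper action,
strip deformation, handlebody}

\begin{abstract}
Let $\G$ be a group of affine transformations of $\R^3$ which acts
freely and properly and is not virtually solvable. We prove that $\G$
has a fundamental polyhedron bounded by disjoint crooked planes, and
that $\R^3/\G$ is an open handlebody. The associated hyperbolic surface
may have cusps, and $\G$ need not be finitely generated. In the finitely
generated case we identify the proper affine deformations with the strip
deformations along filling systems of arcs.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M=\R^3/\G$ be a \emph{complete affine $3$-manifold}, so that $\G$
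is a group of affine transformations acting freely and properly
discontinuously. Suppose that $\G$ is not virtually solvable. The first
examples were found by Margulis~\cite{Ma}. By work of
Fried--Goldman~\cite{FG} and Mess~\cite{Me}, $\G$ is a free group of
isometries of Minkowski space $\E$, and its linear part is the holonomy
group of a noncompact hyperbolic surface $\Sigma$.

Drumm~\cite{Dr} constructed such groups from piecewise linear surfaces
called \emph{crooked planes}. A \emph{crooked fundamental polyhedron}
for $\G$ is a fundamental domain
\[
\Delta=\E\setminus\bigcup_i \operatorname{int}(\HS_i\cup\HS_{-i}),
\]
where the $\HS_{\pm i}$ form a locally finite family of pairwise
disjoint closed crooked half-spaces, and $\G$ has a free basis
$(\gamma_i)$ with
$\gamma_i\HS_{-i}=\E\setminus\operatorname{int}\HS_i$.
Charette, Drumm and Goldman~\cite{CDG1} stated the following two
conjectures. The second goes back to Drumm--Goldman~\cite{DG}.

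\begin{conj*}
$M$ is homeomorphic to an open handlebody.
\end{conj*}

\begin{conj*}
$\G$, or a subgroup of finite index, has a crooked fundamental
polyhedron.
\end{conj*}

They proved both when $\Sigma$ is a three-holed sphere, and later for
all groups of rank two~\cite{CDG2}. When $\Sigma$ is convex cocompact,
the first conjecture was proved by Choi--Goldman~\cite{ChG} and by
Danciger--Gu\'eritaud--Kassel~\cite{DGK1}, and the second by
Danciger--Gu\'eritaud--Kassel~\cite{DGK2}.
Choi--Drumm--Goldman~\cite{ChDG} proved the first for finitely generated
groups with parabolic elements. For these groups Danciger, Gu\'eritaud
and Kassel have announced a proof of the second, and Choi has announced
a decomposition by ``quasi-disjoint'' crooked planes (see
\cite{ChDG,Ch}); to our knowledge neither has appeared. All of this work
assumes that $\G$ is finitely generated. We prove both conjectures
without that assumption.

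\begin{thmA*}
Let $\G$ be a group of affine transformations of $\R^3$ which acts
freely and properly discontinuously and is not virtually solvable. Then
$\G$ has a crooked fundamental polyhedron, and $\R^3/\G$ is homeomorphic
to an open handlebody.
\end{thmA*}

The polyhedron has finitely many sides exactly when $\G$ is finitely
generated. In general, an open handlebody is the interior of a manifold
built from a locally finite family of $0$-handles and $1$-handles. By
Selberg's lemma, Theorem~A also gives the finite-index statement for
finitely generated groups with torsion.

The main theorem of \cite{CDG1} also shows that the proper affine
deformations of a three-holed sphere form two opposite octants. Its
general form uses Thurston's \emph{strip deformations}~\cite{Th}, which
pull a surface apart along geodesics. An \emph{arc} of $\Sigma$ is a
geodesic which joins two ends and is perpendicular to the boundary of
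the convex core wherever it meets it. The \emph{waist} of a strip is its
narrowest place.

\begin{thmB*}
Let $\Sigma$ be a noncompact complete hyperbolic surface with finitely
generated nonabelian fundamental group. On each arc fix a point in the
interior of the convex core. The classes of proper affine deformations
form two opposite open convex cones $\pm U$. The cone $U$ consists of
the infinitesimal strip deformations which have their waists at the
chosen points and are supported on disjoint arcs cutting $\Sigma$ into
disks.
\end{thmB*}

For convex cocompact $\Sigma$ this is due to
Goldman--Labourie--Margulis~\cite{GLM} and
Danciger--Gu\'eritaud--Kassel~\cite{DGK2}. The latter also prove that
the strips are unique, which we do not address. When there are cusps, a
properness criterion in terms of Margulis invariants is given in
\cite{ChDG}, and stability of properness in \cite{Ch}.

We take from \cite{DGK1,DGK2} the model of $\E$ by Killing fields, the
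use of expanding vector fields, and the passage from strips to crooked
planes. Our proof that the strips exist is different. To a linear
functional on the deformation space we attach a family of ``shortest''
arcs, by a construction in the spirit of Mess~\cite{Me} and
Epstein--Penner~\cite{EP}. These arcs never cross, and Kakutani's fixed
point theorem produces the strips (\S\ref{sec:finite}). The argument
treats cusps and funnels alike, and it lets the waists depend on the
solution.

That freedom is what we need for infinitely generated groups. We exhaust
$\G$ by finitely generated subgroups and pass to a limit of strip
deformations. With arbitrary waists, the limiting crooked planes could
overlap along their wings or accumulate in $\E$. In
\S\ref{sec:balanced} we choose the waists so that, uniformly along the
exhaustion, a crooked plane can come near an orbit point only if few
strips lie between them. The polyhedron is built in \S\ref{sec:domain},
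and the topology of $M$ is determined in \S\ref{sec:top}.

\section{Lorentzian geometry}\label{sec:lor}

Let $\V$ be $\R^3$ with an inner product $v\cdot w$ of signature
$(2,1)$. The hyperbolic plane $\Ht$ is the set of future unit timelike
vectors, and the closed disk $\Hb$ is the set of rays in the closed
future cone. We represent an ideal point $t$ by any of its null vectors,
and call $t$ \emph{normalized at} $z\in\Ht$ if $|z\cdot t|=1$. We write
$|v|$ for a fixed Euclidean norm. The symbols $\lesssim$ and $\asymp$
denote inequality and equality up to positive multiplicative constants.

Let $\g$ be the space of skew endomorphisms of $\V$, that is, of Killing
fields on $\Ht$. For $X\in\g$ put
\[
X[z,w]:=-z\cdot Xw=-X[w,z].
\]
This is the derivative of $\cosh\dist(z,w)$ when $w$ moves by $X$ and
$z$ is fixed. Minkowski space $\E$ is an affine space over $\g$. Its
orientation-preserving isometries are the affine maps whose linear part
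is the adjoint action of an element of $\Isom(\Ht)$. The affine
deformations of a group $\G\subset\Isom(\Ht)$ are classified, up to
translation, by $H^1(\G,\g)$.

If $\gamma$ has an axis in $\Ht$ from $g_-$ to $g_+$, its
\emph{Margulis invariant} is
\begin{equation}\label{eq:alpha}
\alpha(\gamma)=\frac{(\gamma x-x)[g_-,g_+]}{|g_-\cdot g_+|}.
\end{equation}
It does not depend on $x\in\E$, and it is linear in the cohomology
class. We use the following facts about a finitely generated group which
satisfies the hypotheses of Theorem~A.
\begin{itemize}
\item It is conjugate to a group of orientation-preserving isometries of
$\E$, and its linear part is a discrete embedding in $\Isom(\Ht)$
\cite{FG}.
\item The linear part is not cocompact \cite{Me}.
\item All its Margulis invariants have the same sign \cite{Ma}.
\end{itemize}
The first and third facts extend to any $\G$ as in Theorem~A. Indeed, by
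the Tits alternative $\G$ contains a free group of rank two, whose
linear part preserves only one Lorentzian form up to scale. So all the
finitely generated subgroups containing it preserve the same form. A
nonelementary group of isometries of $\Ht$ is discrete if its finitely
generated subgroups are \cite{Jo}.

Thus $\G$ acts on $\Ht$ as a torsion-free nonelementary discrete group.
After conjugating by a point reflection of $\E$, which replaces crooked
planes by their mirror images, we assume that $\alpha>0$. Let
$\Omega\subset\Ht$ be the interior of the convex hull of the limit set,
and $\overline\Omega$ its closure in $\Hb$.

A \emph{monotone family} for an affine deformation is an equivariant map
$z\mapsto x_z$, from a dense subset of $\Omega$ to $\E$, such that
\[
D(z,w):=\frac{(x_w-x_z)[z,w]}{\sinh\dist(z,w)}\ \ge\ 0
\qquad\text{for } z\ne w.
\]

\begin{lemma}\label{lem:return}
Let $Q\subset\Omega$ be compact, with a compact neighborhood
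$Q'\subset\Omega$. Let $K\subset\E$ be compact and $R>0$. There is a
compact $K'\subset\E$, depending only on these data, with the following
property. Suppose a monotone family maps $Q'$ into $K$. If $z,w\in Q$
satisfy $\dist(z,\gamma w)\ge1$ and $D(z,\gamma w)\le R$, then $K'$
meets $\gamma K'$.
\end{lemma}

\begin{proof}
Put $w'=\gamma w$, $L=\dist(z,w')$ and $X=x_{w'}-x_z$. Write
$z=g_++g_-$ and $w'=e^Lg_++e^{-L}g_-$ with $g_\pm$ null, and let $m$ be
a unit vector orthogonal to both. Then $0\le X[g_-,g_+]\le R/2$.

For $z_1$ near $z$, monotonicity gives
$X[z_1,w']\ge(x_{z_1}-x_z)[z_1,w']\ge-Ce^L$. Take $z_1$ on either side
of $z$ in the direction $m$. Since $X[z,w']\le Re^L$, we obtain
$|X[m,w']|\lesssim e^L$. In the same way $|X[m,z]|\lesssim e^L$. Hence
\[
|X[m,g_+]|\lesssim1,\qquad |X[m,g_-]|\lesssim e^L .
\]
Write $X=X_1+X_2$, where $X_2$ carries the coordinate $X[m,g_-]$ and
$X_1$ the other two. Then $X_1$ is bounded in the frame $(g_+,g_-,m)$ at
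$z$, and $X_2$ is bounded in the frame $(e^Lg_+,e^{-L}g_-,m)$ at $w'$.
So the point $x_z+X_1=\gamma(x_w-\gamma^{-1}X_2)$ lies in
$K'\cap\gamma K'$ for a suitable $K'$.
\end{proof}

\section{Strips and crooked planes}\label{sec:strips}

A \emph{strip} is a geodesic $\ell$ together with a vector $y$ which
represents a point of its closure $\bar\ell$, the \emph{waist}. If $n$
is a unit normal to $\ell$, the Killing field
\[
(y\wedge n)v=(n\cdot v)\,y-(y\cdot v)\,n
\]
pushes $\ell$ in the direction $n$. For $z,w\in\Hb$ with
$n\cdot z\le0\le n\cdot w$,
\begin{equation}\label{eq:strip}
(y\wedge n)[z,w]=|y\cdot z|\,|n\cdot w|+|y\cdot w|\,|n\cdot z| .
\end{equation}

Let $z\in\Ht\setminus\ell$. A point is \emph{beyond} $\ell$, as seen
from $z$, if it lies in the closed half-plane of $\Hb$ which is bounded
by $\ell$ and does not contain $z$. Normalize the endpoints $e_\pm$ of
$\ell$ at $z$, write $y=ae_++be_-$, and let $n$ point away from $z$. For
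an ideal point $t$ beyond $\ell$, normalized at $z$,
\begin{equation}\label{eq:visual}
\delta_\ell(z,t):=(y\wedge n)[z,t]
=a\sin\angle_z(e_+,t)+b\sin\angle_z(e_-,t).
\end{equation}
This is a nonnegative concave function of the direction of $t$. It is at
most
\[
N_\ell(z):=(a+b)\,\angle_z(e_-,e_+).
\]

A \emph{strip lamination} is a $\G$-invariant $\V$-valued Radon measure
$y$ on the space of geodesics meeting $\Omega$, with two properties. The
geodesics in its support, the \emph{leaves}, are pairwise disjoint; and
its density at a leaf $\ell$ represents a point of $\bar\ell$. A point
of $\Omega$ is \emph{generic} if it lies on no atom. The lamination
\emph{realizes} an affine deformation if there is an equivariant map
$z\mapsto x_z\in\E$ on generic points such that
\[
x_w-x_z=\int_z^w y\wedge n .
\]
The integral is over the leaves crossing $[z,w]$, with $n$ pointing
towards $w$. Equivalently, $\gamma\mapsto\int_z^{\gamma z}y\wedge n$
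represents the class of the deformation. By \eqref{eq:strip} the family
$x_z$ is monotone. If $w$ lies on the ray from $z$ to $t$, then
$D(z,w)=\int_z^w\delta_\ell(z,t)$.

\begin{lemma}\label{lem:local}
For each compact $Q\subset\Omega$ there is a finite set $\Phi\subset\G$
with the following property. Suppose that a strip lamination for a
subgroup containing $\Phi$ realizes an affine deformation of that
subgroup. Then the total mass of the leaves meeting $Q$, and the points
$x_z$ for $z\in Q$, are bounded in terms of $Q$ and the translational
parts of the elements of $\Phi$.
\end{lemma}

\begin{proof}
A geodesic $\ell_0$ meeting $Q$ has limit points on both sides. So it is
crossed transversely by the axis of some $\gamma\in\G$, and we may take
this axis in $\Omega$. By \eqref{eq:alpha} and \eqref{eq:strip},
$\alpha(\gamma)$ is the integral of a nonnegative function over the
leaves crossing one period of the axis. After replacing $\gamma$ by a
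power, this bounds the mass of the leaves near $\ell_0$. Finitely many
such neighborhoods cover the geodesics meeting $Q$.

Choose $\gamma_1,\gamma_2$ with different axes, and apply this bound to
the convex hull of $Q\cup\gamma_1Q\cup\gamma_2Q$. It follows that
$\gamma_ix_z-x_z$ is bounded for $z\in Q$ and $i=1,2$. The linear parts
of $\gamma_1,\gamma_2$ have no common fixed vector, so $x_z$ is bounded.
Let $\Phi$ contain the elements used, and enough others that all the
sets considered lie in the interior of the convex hull for
$\langle\Phi\rangle$.
\end{proof}

Lemmas~\ref{lem:return} and~\ref{lem:local} give the following.

\begin{cor}\label{cor:finite}
Suppose $\G$ acts properly on $\E$. Given a compact $Q\subset\Omega$ and
$R>0$, there are finite sets $\Phi,F\subset\G$ as follows. For every
strip lamination realizing the action of a subgroup containing $\Phi$,
and every $\gamma$ in that subgroup, the conditions $z,w\in Q$ and
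$D(z,\gamma w)\le R$ imply $\gamma\in F$.
\end{cor}

We use the description of crooked planes in \cite[\S7]{DGK2}. A point
$z\in\Hb$ is a \emph{nonrepelling fixed point} of $X\in\g$ if $Xz=cz$
with $c\ge0$. In that case
\begin{equation}\label{eq:nonrep}
X[w,z]\ge0\qquad\text{for all }w\in\Hb .
\end{equation}
Every $X\neq0$ has exactly one such point. Let $\h\subset\Hb$ be a
closed half-plane bounded by $\ell$, and $x\in\E$. The \emph{crooked
half-space} $\HS(\h,x)$ is the set of points $x+X$ such that $X$ has a
nonrepelling fixed point in $\h$. Its boundary is the \emph{crooked
plane} $\CP(\ell,x)$, defined by the same condition with $\bar\ell$ in
place of $\h$. The elliptic $X$ form the stem and the hyperbolic $X$
form the two wings. A crooked plane is a properly embedded plane, and
its two sides are the two crooked half-spaces.

Suppose a strip lamination realizes an affine deformation. Call a leaf
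$\ell$ \emph{regular} if it is an atom, or if it bounds no complementary
region of the support. Let $x_\ell$ be the average of the two one-sided
limits of $x_z$ as $z$ tends to a point of $\ell\cap\Omega$, and put
$\CP_\ell=\CP(\ell,x_\ell)$.

\begin{lemma}\label{lem:disjoint}
Suppose the density of $y$ is timelike almost everywhere. Let
$\ell\neq\ell'$ be regular leaves, and $\h,\h'$ the half-planes they
bound which face away from each other. Then $\HS(\h,x_\ell)$ and
$\HS(\h',x_{\ell'})$ are disjoint.
\end{lemma}

\begin{proof}
Suppose $x$ lies in both. Let $z\in\h$ and $z'\in\h'$ be nonrepelling
fixed points of $x-x_\ell$ and $x-x_{\ell'}$. By \eqref{eq:nonrep},
$(x_{\ell'}-x_\ell)[z,z']\le0$. Now $x_{\ell'}-x_\ell$ is the integral
of $y\wedge n$ over the leaves between $\ell$ and $\ell'$, including
half of any atoms at $\ell$ and $\ell'$. By \eqref{eq:strip}, both $z$
and $z'$ lie in the closure of almost all these leaves. By regularity
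the measure is not concentrated on one leaf, so $z=z'$ is a common ideal
endpoint. It is then an eigenvector of $x_{\ell'}-x_\ell$. But
$(y\wedge n)z=|y\cdot z|\,n$, and all these normals $n$ have the same
nonzero image in $z^\perp/\R z$. This is a contradiction.
\end{proof}

\section{The space of proper affine deformations}\label{sec:finite}

In this section $\Sigma=\Ht/\G$ is as in Theorem~B, and the affine
deformation varies in $H^1=H^1(\G,\g)$.

An \emph{end} of $\Omega$ is a parabolic fixed point or a boundary
geodesic. To each end we attach, equivariantly, an ideal point $\xi$ and
a vector $\hx$, both fixed by its cyclic stabilizer. For a cusp, $\xi$
is the fixed point and $\hx$ is a null vector representing it. For a
boundary geodesic, $\xi$ is one of its endpoints, as in \cite{CDG1}, and
$\hx$ is the outward unit normal. Let $P$ be the set of these points
$\xi$.

For distinct $\xi,\eta\in P$, the \emph{arc} $\ell_{\xi\eta}$ is the
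geodesic in the plane spanned by $\hx$ and $\he$. Two arcs cross exactly
when the two pairs of points of $P$ are linked on the circle. A
\emph{strip system} is a strip lamination supported on finitely many
orbits of arcs, with waists in $\overline\Omega$. It \emph{fills} if its
waists lie in $\Omega$ and its arcs cut $\Sigma$ into disks. The arcs
then form a connected graph with vertex set $P$.

For $v\in\V$, let $\J(\xi,\eta;v)\in H^1$ be the class obtained by
jumping by the Killing field $z\mapsto v\times z$ when crossing
$\ell_{\xi\eta}$ from right to left, and equivariantly when crossing its
translates. With the appropriate sign for the cross product, the classes
\[
\J(\xi,\eta;a\hx-b\he),\qquad a,b\ge0,
\]
are those of the strips on $\ell_{\xi\eta}$ with waist in
$\overline\Omega$. The waist is in $\Omega$ when $a,b>0$.

The classes $\J$ span $H^1$, because $\Sigma$ can be cut into a disk
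along arcs. They satisfy
$\J(\xi,\eta;v)+\J(\eta,\zeta;v)=\J(\xi,\zeta;v)$, because the
translates of the triangle with vertices $\hx,\he,\hat\zeta$ are locally
finite in $\Omega$ and so define a $0$-cochain. Hence a linear
functional $\varphi$ on $H^1$ is encoded by vectors $G_\xi\in\V$, for
$\xi\in P$, such that
\[
\varphi\big(\J(\xi,\eta;v)\big)=v\cdot(G_\eta-G_\xi),\qquad
G_{\gamma\eta}-G_{\gamma\xi}=\gamma(G_\eta-G_\xi).
\]
For example, pair the translational part of a generator of the
stabilizer of $\xi$ with $\hx$, and sum over the ends of $\Sigma$ with
the appropriate signs. This gives a functional $\mu$ with $G_\xi=-\hx$.

Put $d(\xi,\eta)=\xi\cdot(G_\eta-G_\xi)$; this is linear in the vector
representing $\xi$. Let $\KK$ be the closed convex cone of functionals
for which every $d(\xi,\eta)$ is nonnegative, and let
\[
U=\{u\in H^1 : \varphi(u)>0\text{ for all }\varphi\in\KK\setminus\{0\}\}.
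\]
This is an open convex cone. For $\varphi\in\KK$ define
\[
\lambda_{\xi\eta}(\varphi)=
\sqrt{\frac{d(\xi,\eta)\,d(\eta,\xi)}{|\xi\cdot\eta|}},\qquad
\lambda(\varphi)=\inf_{\xi\ne\eta}\lambda_{\xi\eta}(\varphi).
\]
The function $\lambda$ is concave and upper semicontinuous. An arc
attaining the infimum is \emph{shortest} for $\varphi$.

Using $\G$, we can put any pair $(\xi,\eta)$ in \emph{standard
position}. This means that $\xi$ is one of finitely many
representatives, whose stabilizer is generated by $\gamma$; that $\eta$
lies in a fixed compact fundamental interval for $\gamma$ on the side of
$\Omega$; and that $|\xi|=|\eta|=1$. Then
\begin{equation}\label{eq:std}
|\xi\cdot\eta|\asymp|\hx\cdot\eta|\asymp|\eta\cdot\gamma\eta|\asymp1,
\qquad
|\xi\cdot\he|\asymp|\hx\cdot\he|\asymp|\he|\gtrsim1,
\end{equation}
and only finitely many pairs have $|\he|$ below a given bound. For $\mu$
we have $d(\xi,\eta)=|\xi\cdot\he|$, so $\mu\in\KK$ and
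$\lambda(\mu)>0$.

Writing $\gamma$ in diagonal or Jordan form, one finds
\begin{align*}
\xi&=c_1(\gamma\eta-\eta)+c_2(\gamma^{-1}\eta-\eta),\\
c_3\hx&=(\gamma\eta-\eta)+(\gamma^{-1}\eta-\eta)-\kappa\eta,
\end{align*}
with $c_i\asymp1$ and $\kappa\ge0$ bounded. The first formula also holds
for the other fixed point of $\gamma$, if there is one. Put
$W=G_\eta-G_\xi$ and $d_\pm=d(\eta,\gamma^{\pm1}\eta)$. By equivariance,
$d_\pm=(\gamma^{\mp1}\eta-\eta)\cdot W$ and $d_-=d(\gamma\eta,\eta)$. So
for $\varphi\in\KK$,
\begin{equation}\label{eq:dpm}
\begin{gathered}
d(\xi,\eta)\asymp d_++d_-,\qquad
\hx\cdot W\asymp d_++d_-+\kappa\,d(\eta,\xi),\\
d_+d_-\gtrsim\lambda(\varphi)^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:short}
Let $\varphi\in\KK$.
\begin{enumerate}
\item $\varphi$ is nonnegative on every strip system. The class of a
filling system lies in $U$.
\end{enumerate}
Suppose also that $\lambda(\varphi)>0$.
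\begin{enumerate}\setcounter{enumi}{1}
\item $\varphi$ is interior to $\KK$. Throughout a neighborhood of
$\varphi$, shortest arcs exist and belong to finitely many orbits. In
particular $\lambda$ is continuous there.
\item Shortest arcs do not cross.
\item If $s$ is the class of a strip on a shortest arc, with waist in
$\overline\Omega$, then $\varphi(s)\le C\lambda(\varphi)\mu(s)$. The
constant $C$ does not depend on $\varphi$ or $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:dpm}, $\hx\cdot W\ge0$. If equality holds then
$d_\pm=0$. The vectors $\gamma^{\pm1}\eta-\eta$ span $\hx^\perp$, so
$W\in\R\hx$. By symmetry, if $\varphi$ vanishes on a strip with $a,b>0$
then $W\in\R\hx\cap\R\he=0$. Thus if $\varphi$ vanishes on a filling
system, all the $G_\xi$ are equal and $\varphi=0$.

(2) We first show that $d(\xi,\eta)\ge c\,|\xi\cdot\he|$ for some $c>0$
and all pairs. If not, there are pairs $(\eta,\xi_k)$ in standard
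position, with $\eta$ fixed, such that $d(\xi_k,\eta)\to0$ and
$\xi_k\to v$. Since
$\xi_k\cdot(G_\zeta-G_\eta)=d(\xi_k,\zeta)-d(\xi_k,\eta)$, we get
\begin{equation}\label{eq:min}
z\cdot G_\eta\le z\cdot G_\zeta\qquad\text{for all }\zeta\in P
\end{equation}
when $z=v$. The same holds for $z=\eta$, and so for all $z$ on the
geodesic from $\eta$ to $v$.

The limit point $v$ is not fixed by the stabilizer of $\eta$. Nor is it
fixed by the stabilizer of another $\zeta\in P$, since then the first
relation of \eqref{eq:dpm}, applied to that fixed point, would give
$v\cdot(G_\eta-G_\zeta)>0$. So the geodesic returns, arbitrarily near
$v$, to translates of a compact set $Q\subset\Omega$. Translating back,
we find infinitely many distinct $\eta_j\in P$, each satisfying
\eqref{eq:min} at some $z_j\in Q$.

Choose finitely many $\zeta_i\in P$ whose convex hull contains $Q$ in
its interior. The numbers
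$\zeta_i\cdot G_{\eta_j}\ge\zeta_i\cdot G_{\zeta_i}$ are bounded below,
and $z_j\cdot G_{\eta_j}\le z_j\cdot G_{\zeta_1}$ is bounded above.
Hence the vectors $G_{\eta_j}$ are bounded. On the other hand, for any
pair, the projection of $W$ to the plane of $\xi$ and $\eta$ has
Lorentzian square $2\lambda_{\xi\eta}^2$, so
$W\cdot W\ge2\lambda(\varphi)^2$. The $G_{\eta_j}$ are therefore
uniformly separated, a contradiction.

Next, the classes $\J(\xi,\eta;\xi)$ are bounded when $(\eta,\xi)$ is in
standard position. To see this, fix a generic $p\in\Omega$. The value of
the cocycle on a generator of $\G$ is a sum of terms of size
$|\xi\cdot g^{-1}p|$, over orbit points $g^{-1}p$ within a bounded
distance of $\ell_{\xi\eta}\cap\Omega$. These points lie within a
bounded distance of the ray from $p$ to $\xi$, so the sum is dominated
by a geometric series.

It follows that $d(\xi,\eta)\ge\frac c2|\xi\cdot\he|$ for all
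functionals near $\varphi$. These functionals lie in $\KK$, and by
\eqref{eq:std} they satisfy $\lambda_{\xi\eta}^2\gtrsim|\he|$. This
proves (2).

(3) Scale so that $\lambda(\varphi)=1$. Suppose $A,B,C,D\in P$ are in
cyclic order and that $AC$ and $BD$ are shortest. Choose representing
vectors with $A+C=B+D$ and $|A\cdot C|=1$. Then, for some $0<k<1$,
\[
|B\cdot D|=1,\quad |A\cdot B|=|C\cdot D|=k,\quad
|B\cdot C|=|D\cdot A|=1-k.
\]
Write $d_{AB}=d(A,B)$, and $d_{AA}=0$. The quantity
$d_{Aj}+d_{Cj}-d_{Bj}-d_{Dj}$ does not depend on $j\in P$. Comparing its
values for $j=A,B,C,D$ gives, for all $t,t'$,
\begin{multline*}
(1-t)d_{BD}+t\,d_{DB}+t'd_{AC}+(1-t')d_{CA}\\
=\big(t\,d_{AB}+(1-t')d_{BA}\big)+\big(t'd_{BC}+t\,d_{CB}\big)\\
+\big((1-t)d_{CD}+t'd_{DC}\big)+\big((1-t')d_{DA}+(1-t)d_{AD}\big).
\end{multline*}
Write $d_{BD}=1/d_{DB}=\tan\theta$ and $d_{CA}=1/d_{AC}=\tan\theta'$,
with $\theta,\theta'\in(0,\pi/2)$, and take $t=\sin^2\theta$,
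$t'=\sin^2\theta'$. The left side equals
$2\sin(\theta+\theta')\cos(\theta-\theta')$. Apply the
arithmetic--geometric mean inequality to each bracket, using
$d_{ij}d_{ji}\ge|i\cdot j|$. The right side is at least
\[
2\sqrt k\,\sin(\theta+\theta')+2\sqrt{1-k}\,\cos(\theta-\theta').
\]
This exceeds the left side, since $\sqrt k+\sqrt{1-k}>1$.

(4) Let $\ell_{\xi\eta}$ be shortest, with $(\xi,\eta)$ in standard
position, and write $\lambda=\lambda(\varphi)$. By \eqref{eq:dpm},
$d(\xi,\eta)\gtrsim\lambda$, so
\[
d(\eta,\xi)=\lambda^2|\xi\cdot\eta|/d(\xi,\eta)
\lesssim\lambda\,|\eta\cdot\hx| .
\]
The inequality between the outer terms does not depend on the position
of the pair. Exchanging $\xi$ and $\eta$ gives
$d(\xi,\eta)\lesssim\lambda|\xi\cdot\he|$. By \eqref{eq:std} and
\eqref{eq:dpm},
\[
\hx\cdot W\lesssim\lambda\,|\hx\cdot\he|
\le\lambda\,\mu\big(\J(\xi,\eta;\hx)\big).
\]
The same holds for the strip $\J(\eta,\xi;\he)$, and $s$ is a
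nonnegative combination of the two.
\end{proof}

A \emph{waist rule} assigns a nonempty compact interval
$\Theta(\ell,\sigma)\subset\ell\cap\Omega$ to each arc $\ell$ and each
invariant sum $\sigma$ of strips on finitely many orbits of arcs, which
are allowed to cross. We require that $\Theta$ be equivariant, and that
its graph be closed as the weights and waists of $\sigma$ vary on a
fixed finite set of orbits.

\begin{prop}\label{prop:kak}
Let $u\in U$. For every waist rule, $u$ is the class of a strip system
$\sigma$ whose waist on each leaf $\ell$ lies in $\Theta(\ell,\sigma)$.
The leaves belong to a finite set of orbits which depends only on $u$.
\end{prop}

\begin{proof}
Put $\mu_1=\mu/\mu(u)$, and take $C$ as in Lemma~\ref{lem:short}(4) with
$\mu_1$ in place of $\mu$. Fix $0<\epsilon<\min(\lambda(\mu_1),1/C)$.
The set
\[
S=\{\varphi\in\KK:\varphi(u)=1,\ \lambda(\varphi)\ge\epsilon\}
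\]
is compact and convex, and contains $\mu_1$. By
Lemma~\ref{lem:short}(2), the arcs which are shortest for some
$\varphi\in S$ form a finite set $\mathcal A$ of orbits.

Let $c$ range over the probability vectors on $\mathcal A$. Let $\omega$
range over the choices of a waist in $\overline\Omega$ for each orbit in
$\mathcal A$; this is a cube. Let $\sigma(c,\omega)$ be the combination,
with coefficients $c$, of the strips with waists $\omega$ on which
$\mu_1=1$. To a triple $(\varphi,c,\omega)$ associate the set of triples
$(\varphi',c',\omega')$ such that:
\begin{itemize}
\item $\varphi'$ maximizes $\varphi'(\sigma(c,\omega))$ over $S$;
\item $c'$ is supported on arcs which are shortest for $\varphi$;
\item $\omega'$ lies in $\Theta(\ell,\sigma(c,\omega))$ on each arc
$\ell$ of $\mathcal A$.
\end{itemize}
This correspondence has closed graph and nonempty convex values. By
Kakutani's theorem it has a fixed point $(\varphi,c,\omega)$. By
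Lemma~\ref{lem:short}(3), $\sigma=\sigma(c,\omega)$ is a strip system.
Moreover
\[
1=\mu_1(\sigma)\le\varphi(\sigma)\le C\lambda(\varphi),
\]
so $\lambda(\varphi)>\epsilon$. By Lemma~\ref{lem:short}(2), $\varphi$
is interior to $S$ in the hyperplane $\{\varphi'(u)=1\}$. A linear
function with an interior maximum is constant, so the class of $\sigma$
is a multiple of $u$. Since $\mu_1(\sigma)=\mu_1(u)$, it equals $u$.
\end{proof}

It remains to compare $U$ with the set of proper deformations. Fix the
class $u_0$ of a filling system.

\begin{lemma}\label{lem:dom}
If $\alpha_u\ge c\,\alpha_{u_0}$ for some $c>0$, then $u$ is proper.
\end{lemma}

\begin{proof}
Otherwise $K$ meets $\gamma_jK$ for a compact $K$ and distinct
$\gamma_j$. Pass to a subsequence, multiply the $\gamma_j$ on the right
by a suitable fixed element, and enlarge $K$. We may then assume that
the $\gamma_j$ have axes converging to a geodesic which meets $\Omega$.
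By \eqref{eq:alpha}, $\alpha_u(\gamma_j)$ is bounded.

The tree dual to the filling system is locally finite, and $\G$ acts
freely on it. So the number of arcs crossed in one period of the axis of
$\gamma_j$ tends to infinity. It suffices to show that two consecutive
arcs contribute at least a fixed amount to $\alpha_{u_0}$.

Up to $\G$ there are finitely many pairs of consecutive arcs. Let $n,n'$
be their normals, and take $|g_\pm|=1$. The waists are timelike, so by
\eqref{eq:strip} the contribution is at least a constant times
\[
\frac{|n\cdot g_-|+|n'\cdot g_-|+|n\cdot g_+|+|n'\cdot g_+|}
{|g_-\cdot g_+|}.
\]
The numerator is bounded below unless $g_\pm$ both approach a common
endpoint of the two arcs. There it vanishes to first order, while the
denominator vanishes to at least second order.
\end{proof}

\begin{lemma}\label{lem:closed}
A proper class in the closure of $U$ lies in $U$.
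\end{lemma}

\begin{proof}
Let $u_k\to u$ with $u_k\in U$ and $u$ proper, and choose convergent
cocycles. By Proposition~\ref{prop:kak}, realize $u_k$ by a system
$\sigma_k$ with waists at fixed points of $\Omega$. By the collar
lemma~\cite[Chapter~4]{Bu} there is a compact $Q\subset\Omega$ such that
each simple arc lies in $\G Q$, apart from one segment at each end. By
Lemma~\ref{lem:local} there is a compact $K\subset\E$ containing the
points $x_z$ of all the $\sigma_k$, for $z$ near $Q$. Since $x_z$ is
constant along each side of a leaf, a leaf meeting $Q$ and $\gamma Q$
forces $K$ to meet $\gamma K$ for the action $u_k$.

Suppose the leaves of the $\sigma_k$ range over infinitely many orbits.
Then for each $N$ there are infinitely many $k$ for which such a
$\gamma$ exists with $N\le\dist(Q,\gamma Q)\le N+C$. One $\gamma$ occurs
infinitely often, so $K$ meets $\gamma K$ for the action $u$. Since $N$
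is arbitrary, this contradicts properness.

So a subsequence of the $\sigma_k$ converges to a strip system realizing
$u$. The stabilizer of a complementary region fixes the corresponding
point $x_z$, and is therefore trivial. Hence the system fills, and
$u\in U$ by Lemma~\ref{lem:short}(1).
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $u$ be proper with $\alpha_u>0$. By Lemma~\ref{lem:dom}, every class
on the segment $[u_0,u]$ is proper. The part of this segment in $U$ is
open, contains $u_0$, and is closed by Lemma~\ref{lem:closed}. So
$u\in U$.

Conversely, let $u\in U$. For small $c>0$ the class $u-cu_0$ lies in
$U$, so it is realized by strips and its Margulis invariants are
nonnegative. By Lemma~\ref{lem:dom}, $u$ is proper.
Proposition~\ref{prop:kak} realizes $u$ by a system with the prescribed
waists, and this system fills because the action is free. Finally, every
filling system has its class in $U$.
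\end{proof}

\section{Balanced strip systems}\label{sec:balanced}

Return to the group $\G$ of Theorem~A. Write it as an increasing union
of finitely generated nonelementary subgroups $\G_n$, with corresponding
sets $\Omega_n$. Choose $p\in\Omega_1$ on no arc of any $\G_n$, and
$r>0$ such that the closed ball $B(p,3r)$ lies in $\Omega_1$. For a
given $n$, an \emph{orbit point} is a point of $\G_np$.

Let $\ell$ be an arc, oriented from $e_-$ to $e_+$. The \emph{position}
$s_z$ of a point $z$ is the arclength coordinate of its orthogonal
projection to $\ell$. Let $\omega$ be the position of the waist. In the
notation of \eqref{eq:visual},
\begin{equation}\label{eq:pos}
a/b=e^{2(\omega-s_z)} .
\end{equation}
For an orbit point $z$ put
\[
A^\pm(z,\ell)=\sum_{\ell'}\delta_{\ell'}(z,e_\pm),
\]
where the sum is over $\ell$ itself and the strips separating $z$ from
$\ell$. When $A^+(z,\ell)$ is small, the wing at $e_+$ of the crooked
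plane $\CP_\ell$ passes near $x_z$. To move it away efficiently, the
waist should not lie far ahead of $z$. Different orbit points make
competing demands of this kind, and we give priority to the nearest.

\begin{defn}
A strip system is \emph{balanced} if the following holds for each leaf
$\ell$ and each of its two orientations. For every orbit point $z$ with
$s_z<\omega$ there is an orbit point $z'$ with
\[
s_{z'}\ge\omega\qquad\text{and}\qquad A^-(z',\ell)\le A^+(z,\ell).
\]
\end{defn}

\begin{lemma}\label{lem:few}
Fix $n$, an oriented arc $\ell$, a point $z_0\in\Omega_n$, and $R>0$.
There is a finite set which contains all orbit points $z$ with
$s_z\ge s_{z_0}$ and $A^-(z,\ell)\le R$, for every strip system which
realizes the action of $\G_n$ and has $\ell$ as a leaf.
\end{lemma}

\begin{proof}
The points of $\overline\Omega_n$ with position at least $s_{z_0}$ form
a compact set, and the ray from any of them to $e_-$ meets $\Omega_n$.
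So all these rays meet the interior of one compact $Q\subset\Omega_n$.
For a generic $q\in Q$ on the ray from $z$ we have
$D(z,q)\le A^-(z,\ell)$. Apply Corollary~\ref{cor:finite} to $\G_n$.
\end{proof}

\begin{prop}\label{prop:bal}
The action of $\G_n$ is realized by a balanced strip system $\sigma_n$.
\end{prop}

\begin{proof}
Let $Y$ be a nonempty finite set of orbit points. For a representative
$\ell$ of each orbit of arcs, let $\Theta(\ell,\sigma)$ be the set of
$\omega$ which satisfy the two balancing conditions with $z,z'$
restricted to $Y$.

The first condition defines a closed interval of values of $\omega$
which contains all $\omega\le\min_Ys_z$ and no $\omega>\max_Ys_z$. The
second behaves symmetrically. Every $\omega$ satisfies at least one of
them: compare the least value of $A^+$ on the points of $Y$ below
$\omega$ with the least value of $A^-$ on those above. So $\Theta$ is a
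nonempty compact interval in $\ell\cap\Omega_n$. Its graph is closed,
because $Y$ is finite and $A^\pm$ is continuous in $\sigma$.

The class of the action lies in $U$ by Theorem~B. Apply
Proposition~\ref{prop:kak} for sets $Y_k$ increasing to $\G_np$. The
resulting systems use a fixed finite set of orbits of arcs, so a
subsequence converges to a system realizing the action. Suppose
$s_z<\omega$ in the limit. For large $k$ we obtain $z'_k\in Y_k$ with
$s_{z'_k}\ge\omega_k>s_z$ and $A^-(z'_k,\ell)\le A^+(z,\ell)$, computed
in the $k$th system. By Lemma~\ref{lem:few}, $z'_k$ is constant along a
subsequence. Hence the limit is balanced.
\end{proof}

Discard finitely many $n$, so that Lemma~\ref{lem:local} and
Corollary~\ref{cor:finite} apply to every $\sigma_n$ with $Q=B(p,2r)$.
\emph{From now on all constants are independent of $n$.}

A \emph{conflict of level $R$} consists of an oriented leaf $\ell$ of
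$\sigma_n$ and orbit points $z,z'$ with $A^+(z,\ell)\le R$ and
$A^-(z',\ell)\le R$. Its \emph{length} is $s_{z'}-s_z$.

\begin{lemma}\label{lem:conflict}
For each $R$ there is $T(R)\ge0$ such that every conflict of level $R$
has length at most $T(R)$.
\end{lemma}

We prove Lemma~\ref{lem:conflict} in the Appendix. Since $\sigma_n$ is
balanced, it gives
\begin{equation}\label{eq:waist}
A^+(z,\ell)\le R\quad\Longrightarrow\quad\omega-s_z\le T(R)
\end{equation}
for orbit points $z$, and symmetrically for $A^-$.

\begin{prop}\label{prop:age}
For each $R$ there is $R'$ with the following property. Let
$z\in B(p,r/2)$ and $q\in\Omega_n$ be generic for $\sigma_n$, and let
$t$ be an ideal point beyond every leaf crossing $[z,q]$. Then, summing
over these leaves,
\[
\sum\delta_\ell(z,t)\le R\quad\Longrightarrow\quad\sum N_\ell(z)\le R'.
\]
\end{prop}

\begin{proof}
The leaves meeting $B(p,r)$ have bounded total mass, and so contribute a
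bounded amount to each sum. For the other leaves, \eqref{eq:strip} shows
that $\delta_\ell$ and $N_\ell$ change by bounded factors when $z$ is
replaced by $p$. So we may assume $z=p$.

Let $\ell$ be one of these other leaves. Its visual angle
$\theta=\angle_p(e_-,e_+)$ is bounded away from $\pi$. Orient it so that
$e_+$ is the endpoint visually nearer to $t$. By concavity,
$\delta_{\ell'}(p,e_+)\le2\delta_{\ell'}(p,t)$ for each $\ell'$ counted
in $A^+(p,\ell)$. Hence $A^+(p,\ell)\le2R$, and $a\le e^{2T(2R)}b$ by
\eqref{eq:pos} and \eqref{eq:waist}. Since
$\angle_p(e_-,t)\ge\theta/2$,
\[
N_\ell(p)=(a+b)\theta\lesssim e^{2T(2R)}\,b\,\theta
\lesssim e^{2T(2R)}\,\delta_\ell(p,t).
\]
Now sum over $\ell$.
\end{proof}

\section{Crooked fundamental domains}\label{sec:domain}

We have $\Omega=\bigcup\Omega_n$. By Lemma~\ref{lem:local}, after
passing to a subsequence, the $\sigma_n$ converge weakly to a strip
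lamination $y$ which realizes the action of $\G$. For leaves of
$\sigma_n$ meeting a given compact subset of $\Omega$, the same lemma
bounds $A^\pm(p,\ell)$, and then \eqref{eq:waist} bounds $|\omega-s_p|$.
So the density of $y$ is timelike almost everywhere, and
Lemma~\ref{lem:disjoint} applies.

Replace $p$ by a point within distance $r/2$ of it which is generic for
$y$ and for every $\sigma_n$. Proposition~\ref{prop:age} applies with
$z$ equal to this new $p$.

The Lorentzian length of $y$ is an invariant transverse measure on the
leaves. Let $\TT$ be the dual $\R$-tree, in which each atom becomes a
segment (see \cite{MS}), and let $\tau_p\in\TT$ be the point containing
$p$. Call a point of $\TT$ \emph{regular} if it is interior to the
segment of an atom or corresponds to a nonatomic regular leaf. All but
countably many points are regular, and each regular point determines a
regular leaf.

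Let $Z_R$ be the set of $\tau\in\TT$ such that the integral of
$N_\ell(p)$ along $[\tau_p,\tau]$ is at most $R$; atoms are counted in
proportion to the part traversed. This is a subtree, and it meets each
segment in a closed set. Each compact segment lies in some $Z_R$.

\begin{lemma}\label{lem:FR}
The set $F_R=\{\gamma\in\G:Z_R\cap\gamma Z_R\ne\emptyset\}$ is finite.
Consequently $\G$ acts freely on $\TT$, and a compact segment meets only
finitely many translates of $Z_R$.
\end{lemma}

\begin{proof}
If $\tau\in Z_R\cap\gamma Z_R$, then $[\tau_p,\gamma\tau_p]$ is covered
by $[\tau_p,\tau]$ and $[\gamma\tau_p,\tau]$. A leaf contributes at most
$N_\ell(p)$, and at most $N_\ell(\gamma p)$, to $D(p,\gamma p)$. So
$D(p,\gamma p)\le2R$, and Corollary~\ref{cor:finite} applies. The other
assertions follow, since $\G$ is torsion-free.
\end{proof}

Define the \emph{depth} of a regular leaf $\ell$ from $p$ to be the
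smaller of the two numbers $(x_\ell-x_p)[p,e_\pm]$, where the endpoints
are normalized at $p$. If $p\in\ell$ the depth is zero. For a compact
$K\subset\E$ put
\[
C_K=\max\big\{(x-x_p)[p,w]/|p\cdot w| : x\in K,\ w\in\Hb\big\}.
\]
If $\CP_\ell$ meets $K$, then $\ell$ has depth at most $C_K$. Indeed, if
$x\in K$ and $x-x_\ell$ has a nonrepelling fixed point $w\in\bar\ell$,
then $(x_\ell-x_p)[p,w]\le C_K|p\cdot w|$ by \eqref{eq:nonrep}, and $w$
is a nonnegative combination of $e_\pm$.

\begin{lemma}\label{lem:depth}
For each $R$ there is $R'$ such that, if a regular leaf has depth at
most $R$, then all its points in $\TT$ lie in $Z_{R'}$.
\end{lemma}

\begin{proof}
We may assume $p\notin\ell$. For one endpoint $e$ of $\ell$, the
integral of $\delta_{\ell'}(p,e)$ over the leaves from $p$ to $\ell$,
including all of any atom at $\ell$, is at most $2R$. Choose an ideal
point $t$ near $e$ and strictly beyond $\ell$. Then choose $q\in\Omega$
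just beyond $\ell$, generic for $y$ and all $\sigma_n$. We can arrange
that $\int_p^q\delta_{\ell'}(p,t)<2R+1$.

The leaf $\ell$ is a limit of leaves of the $\sigma_n$. So the leaves of
the $\sigma_n$ crossing $[p,q]$ accumulate only on geodesics which do
not cross $\ell$. Such a geodesic either lies between $p$ and $\ell$, or
is close to $\ell$. Thus, if $q$ is close enough to a given point of
$\ell$ and $n$ is large, $t$ is beyond every leaf of $\sigma_n$ crossing
$[p,q]$. Apply Proposition~\ref{prop:age} and let $n\to\infty$. This
bounds $\int_p^qN_{\ell'}(p)$ in terms of $R$.
\end{proof}

Choose $R_1<R_2<\cdots$ tending to infinity, such that the leaves of
depth at most $k$ have all their points in $Z^k:=Z_{R_k}$. Put
$F^k=F_{R_k}$ and $\G^k=\langle F^k\rangle$. These groups increase to
$\G$. Put $Z^0=\emptyset$. Every $\gamma\neq1$ has an axis in $\TT$.

\begin{lemma}\label{lem:axis}
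Let $k\ge1$. If all regular points of the axis of $\gamma\ne1$ lie in
$\G Z^k$, then $\gamma$ is conjugate into $\G^k$.
\end{lemma}

\begin{proof}
Take $\tau$ on the axis. Finitely many translates of $Z^k$ meet
$[\tau,\gamma\tau]$. They meet it in closed sets and contain a dense
subset, so they cover it. Hence there is a chain $h_0Z^k,\dots,h_mZ^k$
of successively intersecting translates with $\tau\in h_0Z^k$ and
$\gamma\tau\in h_mZ^k$. Then $h_i^{-1}h_{i+1}\in F^k$ and
$h_m^{-1}\gamma h_0\in F^k$, so $h_0^{-1}\gamma h_0\in\G^k$.
\end{proof}

\begin{proof}[Construction of the polyhedron in Theorem~A]
For $k\ge1$, let $X_k$ be the union of the $\G^k$-translates of the
segments $[\tau_p,f\tau_p]$ with $f\in F^k$. It is a $\G^k$-invariant
subtree, so it contains the axes of the nontrivial elements of $\G^k$.
By Lemma~\ref{lem:FR}, each of these segments meets only finitely many
of the others. So $X_k$ is a simplicial tree with finitely many orbits
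of edges.

For each orbit of edges which contains a regular point outside
$\G Z^{k-1}$, choose one such point. Let $\mathfrak C$ be the family of
all $\G$-translates of the crooked planes $\CP_\ell$ of the chosen
points, for all $k$. By Lemma~\ref{lem:disjoint}, distinct planes of
$\mathfrak C$ are disjoint, and they are nested in the same way as their
leaves.

\emph{The family is locally finite.} Let $K\subset\E$ be compact and
$k\ge C_K$. A plane meeting $K$ has all its points of $\TT$ in $Z^k$. It
therefore belongs to one of the finitely many orbits chosen at the
stages $1,\dots,k$. By Lemma~\ref{lem:FR}, each of these orbits has only
finitely many points in $Z^k$.

\emph{No $\gamma\ne1$ preserves a component of
$\E\setminus\bigcup\mathfrak C$.} Let $k$ be least such that $\gamma$ is
conjugate into $\G^k$; we may assume $\gamma\in\G^k$. By
Lemma~\ref{lem:axis}, or trivially if $k=1$, its axis has a regular
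point outside $\G Z^{k-1}$. The axis is a union of edges of $X_k$, so it
contains a translate of a chosen point. Let $\CP$ be the corresponding
plane. The planes $\gamma^j\CP$, for $j\in\mathbb Z$, are distinct and
nested in order. A $\gamma$-invariant component would lie on the same
side of all of them. A path from it to $\CP$ would then cross infinitely
many planes, contrary to local finiteness.

No $\gamma\neq1$ preserves a plane of $\mathfrak C$, since it would fix
the vertex. So $\G$ acts freely, and without inversions, on the
simplicial tree dual to $\mathfrak C$. Lift a maximal subtree of the
quotient graph, and let $\Delta$ be the union of the closures of the
corresponding components. Its translates tile $\E$. It is bounded by
planes of $\mathfrak C$, which cut off disjoint crooked half-spaces. The
edges of the quotient graph outside the maximal subtree give a free
basis of $\G$ pairing these planes. Thus $\Delta$ is a crooked
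fundamental polyhedron.
\end{proof}

\section{The topology of the quotient}\label{sec:top}

When $\Delta$ has infinitely many sides, the topology of $M$ is not
evident from it. We instead compare $M$ with a line bundle, as
\cite{DGK1} does in the convex cocompact case. Our lines may intersect,
so the comparison map will be cell-like. Let
\[
\EE=\big\{(z,x)\in\overline\Omega\times\E:
(x-x_w)[w,z]\ge0\text{ for all generic }w\in\Omega\big\}.
\]
This is a closed $\G$-invariant set.

Choose an origin in $\E$, and use the Klein model, writing
$z=(\zeta,1)$. Each $x\in\E$ then defines a Euclidean Killing field
$v_x$ on $\R^2$ such that
\[
(x'-x)[z,z']=\big\langle\zeta'-\zeta,\ v_{x'}(\zeta')-v_x(\zeta)\big\rangle .
\]
We identify $z$ with $\zeta$. A pair $(\zeta,v)$ determines the line
$\{x:v_x(\zeta)=v\}$ in $\E$. Call two pairs \emph{compatible} if
$\langle\zeta-\zeta',v-v'\rangle\ge0$. Put $V(w)=v_{x_w}(w)$; the pairs
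$(w,V(w))$ are pairwise compatible. Let
$\VV\subset\overline\Omega\times\R^2$ be the set of pairs compatible
with all of them. Then $\EE$ is an affine line bundle over $\VV$.

We use the theorem of Debrunner and Flor~\cite{DF}. Let $C\subset\R^2$
be compact and convex, and consider a set of pairwise compatible pairs
in $C\times\R^2$. For every continuous $f\colon C\to\R^2$ there is
$\zeta\in C$ such that $(\zeta,f(\zeta))$ is compatible with all of
them.

\begin{lemma}\label{lem:minty}
$\VV$ is homeomorphic to $\R^2$. The projection $\EE\to\E$ is a proper
surjection with compact convex fibers.
\end{lemma}

\begin{proof}
We claim that any two elements $(\zeta,v),(\zeta',v')$ of $\VV$ are
compatible. Let $m=(\zeta+\zeta')/2$, fix a generic $c\in\Omega$, and
let $w=m+\epsilon(c-m)$ be generic. Compatibility with $(w,V(w))$, and
then of $(w,V(w))$ with $(c,V(c))$, gives
\[
\langle v,\zeta-w\rangle+\langle v',\zeta'-w\rangle
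\ge2\epsilon\langle V(w),m-c\rangle
\ge2\epsilon\langle V(c),m-c\rangle .
\]
Letting $\epsilon\to0$ proves the claim.

As in Minty~\cite{Mi}, it follows that $(\zeta,v)\mapsto\zeta+v$ is
injective on $\VV$, with Lipschitz inverse. It is onto $\R^2$ by the
Debrunner--Flor theorem with $f(\zeta)=a-\zeta$, for $a\in\R^2$. The
same theorem with $f=v_x$ shows that $\EE\to\E$ is onto. This map is
proper because $\overline\Omega$ is compact. Its fibers are convex
because the conditions defining $\EE$ are linear in $z$.
\end{proof}

\begin{lemma}\label{lem:lines}
$\G$ acts properly on $\VV$.
\end{lemma}

\begin{proof}
The lines in a compact subset of $\VV$ all meet one compact set
$K\subset\E$. So it suffices to show that, for $k\ge C_K$ and
$\gamma\notin F^k$, no line of $\VV$ meets both $K$ and $\gamma K$. The
subtrees $Z^k$ and $\gamma Z^k$ are disjoint. So some regular leaf
$\ell$ separates $p$ from $\gamma p$ and has depth greater than $C_K$
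from both.

Suppose a line of $\VV$ over $z$ contains $x\in K$ and
$x'\in\gamma K$. Consider the linear function
\[
f(w)=(x-x_\ell)[w,z]=(x'-x_\ell)[w,z].
\]
It vanishes at $z$. It is nonnegative on $\ell\cap\Omega$, as we see by
taking limits from both sides in the definition of $\EE$.

If $z$ is beyond $\ell$ as seen from $p$, then $z=ap+bt$, where $b>0$
and $t$ is an ideal point beyond $\ell$, normalized at $p$. By
concavity, $(x_\ell-x_p)[p,t]$ is at least the depth of $\ell$. Hence
\[
f(p)=b\big((x-x_p)[p,t]-(x_\ell-x_p)[p,t]\big)<0 .
\]
Similarly $f(\gamma p)<0$ if $z$ is beyond $\ell$ as seen from
$\gamma p$.

If $z\in\bar\ell$, both inequalities hold, and $f<0$ at the point where
$[p,\gamma p]$ crosses $\ell$. Otherwise $\ell$ strictly separates $z$
from one of the two points, say $p$, and $f<0$ where $[p,z]$ crosses
$\ell$. In both cases the crossing point lies in $\ell\cap\Omega$, a
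contradiction.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~A]
By Lemmas~\ref{lem:minty} and~\ref{lem:lines}, $\VV/\G$ is an aspherical
surface. It is noncompact because $\G$ is free. So it is the interior of
a surface built from $0$-handles and $1$-handles, and the line bundle
$\EE/\G$ over it is an open handlebody.

The map $\EE/\G\to M$ is a proper surjection whose fibers are compact
convex sets, and hence are cell-like. By the theorem of Armentrout and
Siebenmann~\cite{Ar,Si}, a proper cell-like map between $3$-manifolds
without boundary is a limit of homeomorphisms, provided that its source
contains no fake $3$-cell. Our source is covered by $\R^3$, so $M$ is
homeomorphic to $\EE/\G$.
\end{proof}

\appendix
\section*{Appendix. Proof of Lemma~\ref{lem:conflict}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Fix $R$. Constants may depend on $R$, but not on $n$ or on the conflict.
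By Corollary~\ref{cor:finite} there is a function $L$ such that, for
orbit points $z,z'$ and generic $q\in B(z',2r)$,
\begin{equation}\label{eq:L}
D(z,q)\le\rho\quad\Longrightarrow\quad\dist(z,z')\le L(\rho).
\end{equation}

We claim that there is $T_0\ge2$ as follows: if there is a conflict of
level $\rho\le2R$ and length $T>T_0$, then there is one of level
$\rho'=\rho/(1-e^{-T})$ and length at least $T+1$.

The claim implies the lemma with $T(R)=T_0$. Indeed,
$\prod_{j\ge2}(1-e^{-j})^{-1}<2$. So a conflict of level $R$ and length
greater than $T_0$ would lead to arbitrarily long conflicts of level
$2R$ in the same system $\sigma_n$. This system has finitely many orbits
of leaves, and Lemma~\ref{lem:few}, applied to both orientations of
each, rules this out.

To prove the claim, let $(\ell,z,z')$ be a conflict of level
$\rho\le2R$ and length $T\ge2$. Suppose that no conflict of level
$\rho'$ has length at least $T+1$. We will show that
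$D(z,z')\lesssim1$. Since $T\le\dist(z,z')$, \eqref{eq:L} then bounds
$T$.

\medskip
\noindent\emph{Reduction to leaves nearly asymptotic to $\ell$.}
A leaf crossing $[z,z']$ is either $\ell$, or separates $z$ from $\ell$,
or separates $z'$ from $\ell$. By symmetry it suffices to treat the
leaves $\ell'$ of the first two kinds. They form a nested family. Those
meeting $B(z,r)$ have bounded total mass, and we discard them.

Measure all angles at $z$, and normalize all ideal points at $z$. Orient
$\ell'$ so that $e'_-,e_-,e_+,e'_+$ occur in this order, and write its
waist vector as $ae'_++be'_-$. Put
\[
\theta=\angle(e_-,e_+),\qquad\theta'=\angle(e'_-,e'_+),\qquad
\psi=\angle(e_+,e'_+).
\]
Then $\theta'-\psi\ge\theta$, and $\theta'$ is bounded away from $\pi$.
So by \eqref{eq:visual},
\begin{equation}\label{eq:known}
\sum(a\psi+b\theta)\lesssim\sum\delta_{\ell'}(z,e_+)\le\rho .
\end{equation}

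In the upper half-plane take $\ell=(0,\infty)$, $|z|=1$ and $|z'|=e^T$.
The geodesic through $z$ and $z'$ has Euclidean radius at least
$(e^T-1)/2$, and $\theta\asymp\operatorname{Im}z$. So the directions
from $z$ to $z'$ and to $e_+$ differ by an angle
$\lesssim e^{-T}\theta$. By \eqref{eq:visual}, the contribution of
$\ell'$ to $D(z,z')$ is at most
$\delta_{\ell'}(z,e_+)+C(a+b)e^{-T}\theta$. In view of \eqref{eq:known},
it remains to prove
\begin{equation}\label{eq:goal}
\sum a\,e^{-T}\theta\lesssim1 .
\end{equation}

Let $k_1,k_2\ge1$ be large constants, to be fixed below. By
\eqref{eq:known}, the leaves with $\psi\ge e^{-T}\theta/k_1$, and those
with $a\le e^{2k_2}b$, contribute a bounded amount to \eqref{eq:goal}.
Call the remaining leaves \emph{bad}.

\medskip
\noindent\emph{Competitors.}
Let $\ell'$ be bad, with position function $s'$ and waist position
$\omega'$. Since $\psi\le e^{-T}\theta'$, concavity gives
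\[
\delta_{\ell''}(z,e_+)\ge(1-e^{-T})\,\delta_{\ell''}(z,e'_+)
\]
for each $\ell''$ counted in $A^+(z,\ell')$. Hence
$A^+(z,\ell')\le\rho'\le4R$. By \eqref{eq:pos}, $\omega'>s'_z+k_2$. As
$\sigma_n$ is balanced, there is an orbit point $z''$, a
\emph{competitor} for $\ell'$, with
\begin{equation}\label{eq:comp}
A^-(z'',\ell')\le\rho',\qquad k_2<s'_{z''}-s'_z<T+1 .
\end{equation}
The last inequality is our assumption on conflicts of level $\rho'$.

For large $k_2$, the point $z''$ is at distance at least $r$ from
$\ell'$. Otherwise the ray from $z$ to $e'_+$ would pass through the
interior of $B(z'',2r)$, and \eqref{eq:L} would give
$k_2<\dist(z,z'')\le L(4R)$.

\medskip
\noindent\emph{Two competitors control a group of leaves.}
For $j\ge0$, group together the bad leaves with
$2^j\theta\le\theta'<2^{j+1}\theta$. We will show that in each group
\begin{equation}\label{eq:group}
\sum a\,\theta'\lesssim e^T .
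\end{equation}
Then the $j$th group contributes $\lesssim2^{-j}$ to \eqref{eq:goal},
which finishes the proof.

Let $\ell_1$ belong to the group, with competitor $z''$. Take upper
half-plane coordinates in which $\ell_1$ runs from $0$ to $\infty$ and
$|z|=1$. Then
\[
e^{k_2}<|z''|<e^{T+1},\qquad|\operatorname{Re}z''|\asymp|z''| .
\]
Let $\ell'$ be any leaf of the group, with endpoints $e'_-=\beta_-$ and
$e'_+=\beta_+$. We have $\operatorname{Im}z\asymp\theta'$. The visual
angle $\vartheta$ at $z$ between $\infty$ and a real point $\beta$
satisfies $\sin(\vartheta/2)=\operatorname{Im}z/|z-\beta|$. For
$\beta_+$ this angle is at most $e^{-T}\theta/k_1$, and for $\beta_-$ it
is at least $\theta'/2$. Therefore
\[
|\beta_-|\lesssim1,\qquad|\beta_+|\gtrsim k_1e^T,
\]
with constants independent of $k_1,k_2$. Fix $k_1$ and $k_2$ large. Then
every leaf of the group which lies on the same side of $\ell_1$ as $z''$
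separates $z''$ from $\ell_1$. All such leaves, and $\ell_1$ itself, are
counted in $A^-(z'',\ell_1)$.

The geodesic through $z''$ and $0$ has its other endpoint at
$\beta=|z''|^2/\operatorname{Re}z''$. So $|\beta|\asymp|z''|$, and
$|\beta|\le|\beta_+|/2$ when $k_1$ is large. Let $m$ be the unit normal
of this geodesic. The part $ae'_+$ of the waist vector of $\ell'$
contributes to $A^-(z'',\ell_1)$ the amount
\[
a\,|e'_+\cdot m|
=2a\operatorname{Im}z\,
\frac{|\beta_+|\,|\beta_+-\beta|}{|\beta|\,|z-\beta_+|^2}
\asymp\frac{a\,\theta'}{|z''|}\gtrsim a\,\theta'e^{-T},
\]
with the evident interpretation when $\beta_+=\infty$. By
\eqref{eq:comp}, $\sum a\theta'\lesssim e^T$ when the sum is taken over
$\ell_1$ and the leaves of the group on the same side of $\ell_1$ as
$z''$.

Finally, order the leaves of the group moving away from $z$, and choose
a competitor for each. Apply the last estimate to the last leaf whose
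competitor lies on the side of $z$, and to the first leaf whose
competitor lies on the other side, whenever these exist. Every leaf of
the group comes no later than the former or no earlier than the latter.
This proves \eqref{eq:group}, and with it
Lemma~\ref{lem:conflict}.\qed

\begin{thebibliography}{99}

\bibitem{Ar} S.~Armentrout, \emph{Cellular decompositions of
$3$-manifolds that yield $3$-manifolds}, Mem. Amer. Math. Soc.
\textbf{107} (1971).

\bibitem{Bu} P.~Buser, \emph{Geometry and spectra of compact Riemann
surfaces}, Birkh\"auser, 1992.

\bibitem{CDG1} V.~Charette, T.~Drumm and W.~Goldman, \emph{Affine
deformations of a three-holed sphere}, Geom. Topol. \textbf{14} (2010),
1355--1382.

\bibitem{CDG2} V.~Charette, T.~Drumm and W.~Goldman, \emph{Proper affine
deformation spaces of two-generator Fuchsian groups}, arXiv:1501.04535.

\bibitem{Ch} S.~Choi, \emph{The stability of Margulis space-times with
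parabolic holonomy elements}, arXiv:2606.11694.

\bibitem{ChDG} S.~Choi, T.~Drumm and W.~Goldman, \emph{Tameness of
Margulis space-times with parabolics}, arXiv:1710.09162.

\bibitem{ChG} S.~Choi and W.~Goldman, \emph{Topological tameness of
Margulis spacetimes}, Amer. J. Math. \textbf{139} (2017), 297--345.

\bibitem{DGK1} J.~Danciger, F.~Gu\'eritaud and F.~Kassel, \emph{Geometry
and topology of complete Lorentz spacetimes of constant curvature}, Ann.
Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 1--56.

\bibitem{DGK2} J.~Danciger, F.~Gu\'eritaud and F.~Kassel, \emph{Margulis
spacetimes via the arc complex}, Invent. Math. \textbf{204} (2016),
133--193.

\bibitem{DF} H.~Debrunner and P.~Flor, \emph{Ein Erweiterungssatz f\"ur
monotone Mengen}, Arch. Math. \textbf{15} (1964), 445--447.

\bibitem{Dr} T.~Drumm, \emph{Fundamental polyhedra for Margulis
space-times}, Topology \textbf{31} (1992), 677--683.

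\bibitem{DG} T.~Drumm and W.~Goldman, \emph{Crooked planes}, Electron.
Res. Announc. Amer. Math. Soc. \textbf{1} (1995), 10--17.

\bibitem{EP} D.~Epstein and R.~Penner, \emph{Euclidean decompositions of
noncompact hyperbolic manifolds}, J. Differential Geom. \textbf{27}
(1988), 67--80.

\bibitem{FG} D.~Fried and W.~Goldman, \emph{Three-dimensional affine
crystallographic groups}, Adv. Math. \textbf{47} (1983), 1--49.

\bibitem{GLM} W.~Goldman, F.~Labourie and G.~Margulis, \emph{Proper
affine actions and geodesic flows of hyperbolic surfaces}, Ann. of Math.
\textbf{170} (2009), 1051--1083.

\bibitem{Jo} T.~J{\o}rgensen, \emph{A note on subgroups of
$SL(2,\mathbb C)$}, Quart. J. Math. \textbf{28} (1977), 209--211.

\bibitem{Ma} G.~Margulis, \emph{Complete affine locally flat manifolds
with a free fundamental group}, Zap. Nauchn. Sem. LOMI \textbf{134}
(1984), 190--205.

\bibitem{Me} G.~Mess, \emph{Lorentz spacetimes of constant curvature},
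Geom. Dedicata \textbf{126} (2007), 3--45.

\bibitem{Mi} G.~Minty, \emph{Monotone (nonlinear) operators in Hilbert
space}, Duke Math. J. \textbf{29} (1962), 341--346.

\bibitem{MS} J.~Morgan and P.~Shalen, \emph{Free actions of surface
groups on $\R$-trees}, Topology \textbf{30} (1991), 143--154.

\bibitem{Si} L.~Siebenmann, \emph{Approximating cellular maps by
homeomorphisms}, Topology \textbf{11} (1972), 271--294.

\bibitem{Th} W.~Thurston, \emph{Minimal stretch maps between hyperbolic
surfaces}, arXiv:math/9801039.

\end{thebibliography}

\end{document}
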